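\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\TL}{\mathit{TL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Bounds on supertransitivity]{Bounds on supertransitivity and a moment characterization of free quantum groups}
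\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L37, 20G42 (Primary); 18M20, 46L67 (Secondary)}
\keywords{free orthogonal quantum groups, quantum permutation groups, subfactors, planar algebras, supertransitivity, fusion categories}

\begin{abstract}
We prove that there is an absolute constant $r_0$ such that every $r_0$-supertransitive subfactor planar algebra of index at least $4$ is Temperley--Lieb or has finite depth. If the index is an integer, it must be Temperley--Lieb. For arbitrary indices in a bounded subset of $[4,\infty)$, the supertransitivity of planar algebras other than Temperley--Lieb is bounded. This answers a question of Jones in these three cases. It also gives a free analogue of Larsen's eighth moment conjecture: a single moment of the main character, of an order independent of $N$, distinguishes $O_N^+$ from all its proper quantum subgroups, and likewise for $S_N^+$.
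\end{abstract}

\maketitle

\section*{Introduction}

Wang's quantum groups $O_N^+$ and $S_N^+$ \cite{Wa1,Wa2} are the free versions of the orthogonal and the symmetric group. By Woronowicz's duality \cite{Wo}, one obtains their quantum subgroups by adding new intertwiners to the noncrossing ones. Banica and Speicher \cite{BS} add partitions. This produces quantum groups containing $S_N$. C\'ebron and Weber \cite{CW} asked how to reach quantum subgroups of $O_N^+$ which do not contain $S_N$, and they constructed many by adding spatial partitions; see also \cite{Fa}. In this article we allow arbitrary intertwiners, and we assume no classical symmetry at all. We are guided by two questions.

Firstly, the usual examples, spatial or not, all have a new intertwiner on very few points. Duality gives no reason for this.

\begin{quest}\label{Q1}
Does every proper quantum subgroup of $O_N^+$, or of $S_N^+$, have an additional intertwiner on a bounded number of points?
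\end{quest}

For classical groups, the corresponding statement is Larsen's eighth moment conjecture. Guralnick and Tiep \cite{GT} proved it using the classification of finite simple groups. For free groups it is false, since the shortest relation of a proper quotient may be arbitrarily long. For $O_N^+$ and $S_N^+$ we know of no earlier bound, even one depending on $N$, beyond the small $N$ for which all quantum subgroups have been listed.

Secondly, Question \ref{Q1} is a special case of a problem on subfactors. Every subfactor planar algebra $P$ of index at least $4$ contains the Temperley--Lieb planar algebra $\TL$. It is called \emph{$r$-supertransitive} if the spaces of $r$-boxes agree, $P_r=\TL_r$. With multiply transitive permutation groups in mind, Jones asked the following \cite[Question 3.2.3]{Jo2}.

\begin{quest}\label{Q2}
Is there, for every $r$, an $r$-supertransitive subfactor planar algebra $P\neq\TL$ of index greater than $4$?
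\end{quest}

The extended Haagerup planar algebra \cite{BMPS} is $7$-supertransitive. Upper bounds come from the classification of small index subfactors, which is complete up to index $5\frac14$ \cite{JMS,AMP}, or they concern principal graphs of a prescribed shape. Closest to our work, Calegari, Morrison and Snyder \cite{CMS} bound the length of a tail attached to a \emph{fixed finite graph}. This extends work of Asaeda and Yasuda \cite{AY}, and Calegari and Guo \cite{CG} treat several tails. For further obstructions see \cite{Jo2,BP}, and for recent criteria forcing a commuting square subfactor to be Temperley--Lieb see \cite{BN,NP}.

We answer Question \ref{Q1} affirmatively, with a bound that does not depend on $N$. We answer Question \ref{Q2} negatively for infinite depth, for integer indices, and for every bounded range of indices. No assumption on the principal graph is made. One case of Question \ref{Q2} stays open, namely finite depth with irrational indices tending to infinity.

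\section{Main ideas and main results}

Our central result holds uniformly in the index.

\begin{thmm}[Thm. \ref{ThmDepth}]\label{A}
There is an absolute constant $r_0\geq 8$ such that every $r_0$-supertransitive subfactor planar algebra of index at least $4$ is Temperley--Lieb or has finite depth.
\end{thmm}

Let $j$ be minimal with $P_j\neq\TL_j$ and pick a unit vector $\xi\in P_j$ orthogonal to $\TL_j$. We think of $\xi$ as a pure state on $2j$ legs placed around a circle. Its restriction to fewer than $j$ consecutive legs is known exactly (Section \ref{SectSetting}). The key observation is that a good deal can also be said \emph{beyond} half of the circle. The correlation between two adjacent groups of legs is an intertwiner. Its singular values occur on simple objects of large dimension, so a Hilbert--Schmidt estimate forces them to be small (Section \ref{SectDecoupling}).

The state $\xi$ defines random closed walks of length $2j$ on the principal graph, and we apply the estimate to these walks twice (Section \ref{SectDepth}). The first application gives a spectral gap. If the graph is infinite, the walk therefore has a strong drift. The second application shows that, after conditioning on an early return to the starting point, the drift persists beyond the middle of the remaining loop. This holds for both orientations of the loop, which is absurd.

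Once the depth is finite, Galois theory becomes available (Section \ref{SectArithmetic}). Concerning Question \ref{Q2}, we obtain the following.

\begin{thmm}[Thm. \ref{ThmInteger}, Thm. \ref{ThmBounded}]\label{B}
Let $P$ be a subfactor planar algebra of index at least $4$.
\begin{itemize}
\item[(a)] Suppose that the index is an integer. If $P$ has finite depth, it is not $8$-supertransitive. Hence, if $P$ is $r_0$-supertransitive, then $P=\TL$.
\item[(b)] For every $K$ there is a number $r(K)$ with the following property. If $P$ has index at most $K$ and is $r(K)$-supertransitive, then $P=\TL$.
\end{itemize}
\end{thmm}

Quantum subgroups of $O_N^+$ and $S_N^+$ give planar algebras of index $N^2$ and $N$ respectively. This settles Question \ref{Q1}. We write $h$ for the Haar state, $\chi=\sum_i u_{ii}$ for the main character, and $\Cat_k$ for the Catalan numbers.

\begin{thmm}[Thm. \ref{ThmQG}]\label{C}
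Let $k=r_0$.
\begin{itemize}
\item[(a)] If $N\geq2$ and $G\subseteq O_N^+$ satisfies $h(\chi^{2k})=\Cat_k$, then $G=O_N^+$.
\item[(b)] If $N\geq4$ and $G\subseteq S_N^+$ satisfies $h(\chi^{k})=\Cat_k$, then $G=S_N^+$.
\end{itemize}
\end{thmm}

As a consequence, these quantum groups cannot be approximated by proper quantum subgroups. Moreover, topological generation and inner faithfulness, which a priori involve all tensor powers of $u$, can be tested on a single one (Corollary \ref{CorQG}).

\section{The setting: planar algebras and their first relation}\label{SectSetting}

We begin by fixing the notation.

\subsection{Planar algebras}

Let $P$ be a subfactor planar algebra \cite{Jo1,Jo2} with loop parameter $\delta=q+q^{-1}\geq2$, where $q\geq1$. Its index is $\delta^2$. We work in the associated rigid $C^*$-2-category, see \cite{JMS,AMP}, and we call its $1$-morphisms \emph{objects}. A single string is an object $X$. We omit the sign $\otimes$ between objects and we write $X^n$ for an alternating product of $n$ factors $X$ and $\bar X$. The shading is always the one required by the context. Thus $P_n=\End(X^n)$.

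Let $\Tr$ be the spherical trace, $d(U)=\Tr(1_U)$ and $\|x\|_2=\Tr(x^*x)^{1/2}$. Let $R_U:1\to U\bar U$ be the standard duality morphism. Bending strings by means of these morphisms (Frobenius reciprocity) preserves $\|\cdot\|_2$. The multiplicity of a simple object $Z$ in $U$ is denoted by $[U:Z]$.

If $Y$ and $Z$ are simple and $Z\subseteq YU$, then $Y\subseteq Z\bar U$ and hence $d(Z)\geq d(Y)/d(U)$. Every nonzero projection in $\End(YU)$ thus has trace at least $d(Y)/d(U)$, and so
\begin{equation}\label{EqPP}
\|x\|_2^2\leq\frac{d(U)}{d(Y)}\Tr(x)^2\qquad\text{for all positive }x\in\End(YU).
\end{equation}

\subsection{Jones--Wenzl projections and the principal graph}

Define polynomials by $Q_0=1$, $Q_1=t$ and $Q_{n+1}=tQ_n-Q_{n-1}$. They satisfy
\begin{equation}\label{EqCheb}
Q_n(p+p^{-1})=p^n+p^{n-2}+\dots+p^{-n},\qquad Q_n^2=Q_0+Q_2+\dots+Q_{2n}.
\end{equation}
Let $f_n\in\TL_n$ be the Jones--Wenzl projection, $V_n\subseteq X^n$ its image and $d_n=d(V_n)=Q_n(\delta)$. The left and right partial traces of $f_n/d_n$ over one string equal $f_{n-1}/d_{n-1}$.

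The vertices of the \emph{principal graph} are the classes of simple summands of the objects $X\bar XX\cdots$. We identify the graph with its adjacency matrix $\Gamma(Y,Z)=[YX:Z]$ and we put $\Gamma_n=Q_n(\Gamma)$, so that $\Gamma_n(Y,Z)=[YV_n:Z]$. The graph is connected and bipartite. We have $\Gamma d=\delta d$ and $\|\Gamma\|\leq\delta$. If $\Gamma$ is finite, $P$ is said to have \emph{finite depth}, and then $\|\Gamma\|=\delta$.

\subsection{The first relation}

From here to the end of Section \ref{SectDepth}, we assume that $P\neq\TL$, we let $j$ be minimal with $P_j\neq\TL_j$, and we suppose $j\geq20$. For $m+n<2j$, the space $\Hom(X^m,X^n)$ is then spanned by Temperley--Lieb diagrams. Hence $V_0,\dots,V_{j-1}$ are simple and pairwise inequivalent, and none of them occurs in $V_j$. The object $V_j$ is not simple, because $\dim P_j>\dim\TL_j$.

\begin{lem}\label{LemNorm}
There is an absolute constant $q_0>1$ with $\delta\geq\|\Gamma\|\geq q_0+q_0^{-1}$.
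\end{lem}
\begin{proof}
The graph starts with the path $V_0,\dots,V_{j-1}$, and at least two further edges leave $V_{j-1}$. It is not the Dynkin diagram $D_{j+2}$, which is finite of norm less than $2$. Therefore it contains one of three graphs: a double edge with an adjacent edge, a star with arms of lengths $1,1,1,2$, or a star with arms of lengths $1,2,6$. Each of them properly contains an affine Dynkin diagram, so it has norm greater than $2$.
\end{proof}

The letters $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line. In particular they depend neither on $j$ nor on $\delta$. Since $q\geq q_0$, we have
\[q^n\leq d_n\leq Cq^n,\qquad d_{n+1}\geq qd_n,\qquad\delta\leq2q.\]

\begin{defn}
A \emph{first relation} is a vector $\xi\in\Hom(1,X^{2j})$ with $\|\xi\|_2=1$ which is orthogonal to all Temperley--Lieb diagrams. Choose $L$ cyclically consecutive legs of $\xi$ and bend the others down, obtaining $\xi':X^{2j-L}\to X^L$. We call $\rho=\xi'\xi'^*\in\End(X^L)$ a \emph{reduced density on $L$ legs}.
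\end{defn}

First relations are the lowest weight vectors studied in \cite{Jo2}, except that we need no symmetry under rotation. Rotations and mirror images of first relations are first relations. A partial trace of a reduced density is a reduced density on fewer legs.

\begin{lem}\label{LemDensity}
Let $\rho$ be a reduced density on $L$ legs and let $n=\min(L,2j-L)$.
\begin{itemize}
\item[(a)] We have $\rho=f_L\rho f_L$ and $\Tr(\rho)=1$. If $L<j$, then $\rho=f_L/d_L$.
\item[(b)] If $L\neq j$, then $d_n\rho$ is a projection with image isomorphic to $V_n$. In particular, $\|\rho\|_2^2\leq q^{-n}$.
\item[(c)] If $L=j$, then $\|\rho\|_2^2\leq 2q^{2-j}$.
\end{itemize}
\end{lem}
\begin{proof}
Capping two neighbouring legs of $\xi$ gives an element of $P_{j-1}=\TL_{j-1}$ which is orthogonal to $\TL_{j-1}$, hence zero. So $\xi'=f_L\xi'f_{2j-L}$. For $L<j$ the object $V_L$ is simple, and (a) follows. For $L>j$, the same argument gives $\xi'^*\xi'=f_n/d_n$, which proves (b). For (c), apply \eqref{EqPP} to $\rho\in\End(V_{j-1}X)$.
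\end{proof}

\section{Decoupling beyond half of the circle}\label{SectDecoupling}

We now estimate the correlation between two adjacent groups of legs. Playing a large multiplicity against a Hilbert--Schmidt norm is a well-known device for finite groups, see \cite{SX,Go}. Here, the dimensions $d_{2i}$ take the role of the multiplicities.

\subsection{The correlation form}

Let $Y$ be a simple object. Let $A=X^a$ and $B=X^b$ be shaded in such a way that $YA$ and $YB$ are defined. Then $\bar BA=X^{a+b}$. Throughout this section we assume
\[a,b\geq1,\qquad 2a<j,\qquad b<j.\]

\begin{defn}
Let $\omega\in\End(\bar BA)$ satisfy $\omega=f_{a+b}\,\omega f_{a+b}$. For $y\in\End(YA)$ and $z\in\End(YB)$ we put
\[\Phi_\omega(y,z)=\frac1{d(Y)}\Tr\big[y\,(1_Y\otimes R_B^*\otimes1_A)(z\otimes\omega)(1_Y\otimes R_B\otimes1_A)\big].\]
For $0\leq i\leq a$, let $\omega_i\in\End(X^{b+i})$ be the partial trace of $\omega$ over the last $a-i$ strings.
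\end{defn}

The value $\Phi_\omega(y,z)$ does not change if we compress $y$ by $1_Y\otimes f_a$ and $z$ by $1_Y\otimes f_b$. For $y\in\End(YV_a)$ and $z\in\End(YV_b)$ we use the normalized norms
\[|y|^2=\frac{\|y\|_2^2}{d(Y)d_a},\qquad|z|^2=\frac{\|z\|_2^2}{d(Y)d_b}.\]
For general $y$ and $z$, these symbols refer to the compressions. We call $y\in\End(YV_a)$ a \emph{state} if $y\geq0$ and $\Tr(y)=d(Y)d_a$.

The closed diagram defining $\Phi_\omega(y,z)$ is a ring of three boxes. Two $Y$-strings join $z$ to $y$, two $A$-strings join $y$ to $\omega$, and two $B$-strings join $\omega$ to $z$. Reading it around the ring, we get
\begin{equation}\label{EqRing}
d(Y)\,\Phi_\omega(y,z)=\Tr(\hat z\,\hat\omega\,\hat y),
\end{equation}
where
\[\hat y:\bar YY\to V_a\bar V_a,\qquad\hat\omega:V_a\bar V_a\to V_b\bar V_b,\qquad\hat z:V_b\bar V_b\to\bar YY\]
arise from $y$, $\omega$ and $z$ by bending strings.

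\subsection{The estimate}

For $0\leq i\leq a$, consider the Temperley--Lieb morphism
\[v_i=(f_a\otimes f_a)(1_{X^i}\otimes R_{X^{a-i}}\otimes1_{X^i})f_{2i}:V_{2i}\to V_a\bar V_a.\]
The number $\Theta_i=\|v_i\|_2^2$ is the value of a theta net \cite[Ch. 6]{KL}. With $[n]=d_{n-1}$, it is
\[\Theta_i=\frac{[a+i+1]!\,[a-i]!\,[i]!^2}{[a]!^2\,[2i]!}.\]
We have $[n]!=q^{n(n-1)/2}(1-q^{-2})^{-n}\prod_{s=1}^n(1-q^{-2s})$, and the last product lies between $c$ and $1$. Inserting this, we find
\begin{equation}\label{EqTheta}
\Theta_i\geq c\,q^{a+i}.
\end{equation}
The isometries $w_i=(d_{2i}/\Theta_i)^{1/2}v_i$ realize the decomposition $V_a\bar V_a\cong\bigoplus_{i=0}^aV_{2i}$. For $y\in\End(YV_a)$ we put
\[\epsilon_i(y)=\frac{\|w_i^*\hat y\|_2^2}{d(Y)d_a},\qquad\text{so that}\qquad\sum_{i=0}^a\epsilon_i(y)=|y|^2.\]

\begin{prop}\label{PropKey}
Let $y\in\End(YV_a)$ and $z\in\End(YV_b)$.
\begin{itemize}
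\item[(a)] We have $\displaystyle|\Phi_\omega(y,z)|^2\leq C|z|^2\sum_{i=0}^aq^{b-i}\|\omega_i\|_2^2\,\epsilon_i(y)$.
\item[(b)] If $y$ is a state, then $\epsilon_i(y)\leq Cq^{2i}$ for all $i$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Since $2a<j$, the objects $V_0,V_2,\dots,V_{2a}$ are simple and inequivalent. By Schur's lemma,
\[\hat\omega^*\hat\omega=\sum_i\lambda_iw_iw_i^*,\qquad\text{where}\qquad\lambda_i=\|\hat\omega v_i\|_2^2/\Theta_i.\]
The cups in $v_i$ close the last $a-i$ strings of $\omega$. Hence $\hat\omega v_i$ is a bent version of $\omega_i$, composed with the projection $f_{2i}$. This gives $\lambda_i\leq\|\omega_i\|_2^2/\Theta_i$. By \eqref{EqRing} and the Cauchy--Schwarz inequality,
\[|\Phi_\omega(y,z)|^2\leq\frac{\|z\|_2^2\,\|\hat\omega\hat y\|_2^2}{d(Y)^2}=|z|^2\sum_id_ad_b\lambda_i\,\epsilon_i(y).\]
Finally, $d_ad_b/\Theta_i\leq Cq^{b-i}$ by \eqref{EqTheta}.

(b) Let $y_i\in\End(YV_i)$ be the partial trace of $y$ over the last $a-i$ strings. As in (a), $\|v_i^*\hat y\|_2\leq\|y_i\|_2$. The element $y_i$ is positive of trace $d(Y)d_a$, so $\|y_i\|_2^2\leq d(Y)d_a^2d_i$ by \eqref{EqPP}. Thus $\epsilon_i(y)\leq d_{2i}d_ad_i/\Theta_i\leq Cq^{2i}$.
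\end{proof}

The next statement is the form in which we use this. Note that $a+b$ may be almost $3j/2$.

\begin{cor}\label{CorKey}
Let $\rho\in\End(\bar BA)$ be a reduced density on $a+b$ legs.
\begin{itemize}
\item[(a)] For $\omega=\rho-f_{a+b}/d_{a+b}$, we have $|\Phi_\omega(y,z)|\leq Cq^{b-j+1}|y|\,|z|$.
\item[(b)] If $y$ is a state, then $|\Phi_\rho(y,z)|^2\leq C\big(jq^2+q^{2b-2j}|y|^2\big)|z|^2$.
\end{itemize}
\end{cor}
\begin{proof}
We insert Lemma \ref{LemDensity} into Proposition \ref{PropKey}.

(a) For $b+i<j$ we have $\omega_i=0$. For $b+i\geq j$ we have $\|\omega_i\|_2^2\leq Cq^{b+i-2j+2}$, hence $q^{b-i}\|\omega_i\|_2^2\leq Cq^{2b-2j+2}$.

(b) For $b+i\leq j$ we have $q^{b-i}\|\rho_i\|_2^2\leq2q^{2-2i}$. By Proposition \ref{PropKey}(b), each of these indices contributes at most $Cq^2$ to the sum. For $b+i>j$ we have $q^{b-i}\|\rho_i\|_2^2\leq q^{2b-2j}$.
\end{proof}

\section{From supertransitivity to finite depth}\label{SectDepth}

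Part (a) of Corollary \ref{CorKey} yields a spectral gap, and part (b) bounds the number of loops in the principal graph.

\subsection{A spectral gap}

\begin{prop}\label{PropGap}
Put $\delta'=q^{2/3}+q^{-2/3}$. If $j$ exceeds an absolute constant, the spectrum of $\Gamma$ is contained in $[-\delta',\delta']\cup\{\pm\delta\}$. If in addition $\Gamma$ is infinite, then $\|\Gamma\|\leq\delta'$.
\end{prop}
\begin{proof}
Let $I$ be the set of even vertices, with weights $d(Y)^2$. For even $n$, the Markov matrix
\[M_n(Y,Z)=\frac{\Gamma_n(Y,Z)\,d(Z)}{d(Y)\,d_n}\]
is self-adjoint on $\ell^2(I,d^2)$. Multiplication by $d$ identifies it with $\Gamma_n/d_n$ on $\ell^2(I)$. For real $\phi\in\ell^2(I,d^2)$ we have
\begin{equation}\label{EqDirichlet}
\sum_{Y,Z}d(Y)^2M_n(Y,Z)(\phi(Z)-\phi(Y))^2=2\langle\phi,(1-M_n)\phi\rangle.
\end{equation}

Let $L\in\{j+1,j+2\}$ be even, let $a$ be the largest even number with $2a<j$, and put $b=L-a\leq j/2+4$. Let $\rho$ be a reduced density on $L$ legs and $\omega=\rho-f_L/d_L$. Take a finitely supported real function $\phi$ on $I$. For an object $U$, let $\phi_U\in\End(U)$ act by $\phi(Z)$ on the $Z$-isotypic component. We claim that
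\begin{equation}\label{EqTransport}
\sum_{Y\in I}d(Y)^2\,\Phi_\omega(\phi_{YA},\phi_{YB})=\sum_{Z\in I}d(Z)\phi(Z)\Tr\big[\phi_{Z\bar BA}(1_Z\otimes\omega)\big].
\end{equation}
Indeed, for each pair $Y,Z$ let $s$ run through a basis of $\Hom(YB,Z)$ which is orthonormal for $\|\cdot\|_2$. Then the morphisms $\tilde s=(s\otimes1_{\bar B})(1_Y\otimes R_B)$ form an orthonormal basis of $\Hom(Y,Z\bar B)$, and
\[\phi_{YB}=\sum_{Z,s}d(Z)\phi(Z)s^*s,\qquad1_{Z\bar B}=\sum_{Y,s}d(Y)\tilde s\tilde s^*.\]
Since $\phi_{Z\bar BA}(\tilde s\otimes1_A)=(\tilde s\otimes1_A)\phi_{YA}$, both sides of \eqref{EqTransport} are equal to
\[\sum_{Y,Z,s}d(Y)d(Z)\phi(Z)\Tr\big[\phi_{YA}(\tilde s^*\otimes1_A)(1_Z\otimes\omega)(\tilde s\otimes1_A)\big].\]

By Lemma \ref{LemDensity}(b), the right hand side of \eqref{EqTransport} is $\langle\phi,(M_{2j-L}-M_L)\phi\rangle$. By Lemma \ref{LemDensity}(a), the partial traces of $\omega$ over $A$ and over $\bar B$ both vanish. On the left hand side we may therefore subtract the scalar $\phi(Y)$ from both arguments of $\Phi_\omega$. Now
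\[|\phi_{YA}-\phi(Y)1|^2=\sum_ZM_a(Y,Z)(\phi(Z)-\phi(Y))^2,\]
and likewise for $B$. Corollary \ref{CorKey}(a), the inequality $2|y||z|\leq|y|^2+|z|^2$ and \eqref{EqDirichlet} give the operator inequality
\begin{equation}\label{EqOperator}
M_{2j-L}-M_L\leq Cq^{5-j/2}(2-M_a-M_b).
\end{equation}

Let $t=p+p^{-1}$ with $1\leq p<q$ lie in the spectrum of $\Gamma$. Then $t^2$ lies in the spectrum of $\Gamma^2$ on $\ell^2(I)$. So \eqref{EqOperator} holds with the numbers $m_n=Q_n(t)/Q_n(\delta)$ in place of $M_n$. Put $\kappa=p/q<1$. By \eqref{EqCheb} we have $m_n\geq\kappa^n$. By induction on $n$, the function $Q_{n+1}(x)/(xQ_n(x))=1-Q_{n-1}(x)/(xQ_n(x))$ is nondecreasing for $x\geq2$, whence $m_{n+1}\leq(t/\delta)m_n$. Moreover $\delta-t\geq(1-\kappa)(q-1)$. Altogether,
\[m_{2j-L}-m_L\geq\kappa^j(1-t/\delta)\geq c\,\kappa^j(1-\kappa),\qquad2-m_a-m_b\leq L(1-\kappa).\]
We infer $\kappa^j\leq Cjq^{5-j/2}$. As $q\geq q_0$, this is at most $q^{-j/3}$ once $j$ exceeds an absolute constant. Thus $p\leq q^{2/3}$. The spectrum of $\Gamma$ is symmetric, so the first assertion follows.

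If $\|\Gamma\|=\delta$, then $\delta$ is an isolated point of the spectrum, hence an eigenvalue. So $M_2$ fixes a nonzero real $\phi\in\ell^2(I,d^2)$. By \eqref{EqDirichlet}, $\phi$ is constant. Since $d\geq1$, the set $I$ is finite, and so is $\Gamma$.
\end{proof}

\subsection{Loops in the principal graph}

\begin{prop}\label{PropLoops}
Let $1\leq r<i$ and $4i<j$. Let $Y$ be a vertex with $\ell=\Gamma_{2i}(Y,Y)\neq0$. Then
\[1\leq C\,\|\Gamma_{2r}\|\Big(jq^{2-2r}+\frac1\ell\Big).\]
\end{prop}
\begin{proof}
We put
\[a=2i,\qquad m=2j-2i,\qquad b=j-i+r,\qquad b'=j-i-r.\]
Thus $2a<j$, $b<j$ and $b+b'=m$.

\emph{Step 1: A height function.} Choose a strictly positive square summable function $\eta_0$ on the vertices and let $\eta=\sum_{n\geq0}(2\|\Gamma_{2r}\|)^{-n}\Gamma_{2r}^n\eta_0$. Then $\eta>0$ and $\Gamma_{2r}\eta\leq2\|\Gamma_{2r}\|\eta$. Put $g=d/\eta$. If $g(Z)\leq g(Z')$, then $d(Z)\leq d(Z')\eta(Z)/\eta(Z')$. Hence, for every vertex $Z'$,
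\begin{equation}\label{EqDrift}
\sum_{Z:\,g(Z)\leq g(Z')}\Gamma_{2r}(Z',Z)\,d(Z)\leq2\|\Gamma_{2r}\|\,d(Z').
\end{equation}
Let $\pi_n^Z\in\End(YX^n)$ be the projection onto the $Z$-isotypic component. Adding strings on the right, we view all these projections in a common algebra. They commute, since $\pi_n^Z$ is central in $\End(YX^n)$. Define the projection
\[z=\sum_{g(Z)\leq g(Z')}\pi_{b'}^{Z'}\pi_b^Z\in\End(YX^b).\]
It represents the event that the height does not increase between the times $b'$ and $b$. Using $f_b\leq f_{b'}\otimes f_{2r}$ and \eqref{EqDrift}, we get
\begin{equation}\label{EqZ}
\begin{aligned}
|z|^2\leq\frac{\Tr[z(1_Y\otimes f_b)]}{d(Y)d_b}
&\leq\frac1{d(Y)d_b}\sum_{g(Z)\leq g(Z')}\Gamma_{b'}(Y,Z')\Gamma_{2r}(Z',Z)\,d(Z)\\
&\leq2\|\Gamma_{2r}\|\frac{d_{b'}}{d_b}\leq2\|\Gamma_{2r}\|q^{-2r}.
\end{aligned}
\end{equation}

\emph{Step 2: Reversing loops.} Consider the Hilbert space $H=\Hom(Y,YX^m)$ with inner product $\psi^*\psi'\in\End(Y)=\C$. The projections $\pi_n^Z$ for $n\leq m$ act on $H$ by composition, and so does $z$. The range of $\pi_n^Z$ is spanned by the morphisms $(s\otimes1)s'$ with $s:Z\to YX^n$ and $s':Y\to ZX^{m-n}$.

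For any morphism $\psi:W\to W'U$ put $J\psi=(\psi^*\otimes1_{\bar U})(1_{W'}\otimes R_U):W'\to W\bar U$. As $m$ is even, $J$ is an antiunitary operator on $H$. From $J((s\otimes1)s')=(Js'\otimes1)Js$ we see that $J\pi_n^Z=\pi_{m-n}^ZJ$ on $H$. Conjugation by $J$ therefore exchanges the roles of $b$ and $b'$ in the definition of $z$, and
\begin{equation}\label{EqReverse}
z+J^{-1}zJ\geq1\qquad\text{on }H.
\end{equation}

Bend a first relation $\xi$ into a morphism $X^a\to X^m$ and multiply it by $\sqrt{d_a}$. By Lemma \ref{LemDensity}, the result $u$ is an isometry $V_a\to X^m$. So
\[E_u=(1_Y\otimes u)\Hom(Y,YV_a)\subseteq H\]
has dimension $\ell$. We have $J((1_Y\otimes u)s)=(1_Y\otimes\bar u)Js$, where $\bar u$ comes in the same way from the mirror image of $\xi$. Hence $JE_u=E_{\bar u}$. By \eqref{EqReverse}, the compression of $z$ to one of the spaces $E_u$, $E_{\bar u}$ has trace at least $\ell/2$. Replacing $\xi$ by its mirror image if necessary, we assume that this space is $E_u$.

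\emph{Step 3: Decoupling.} Let $s_1,\dots,s_\ell:Y\to YV_a$ be isometries with orthogonal ranges and put $y=\frac{d_a}\ell\sum_ks_ks_k^*$. This is a state with $|y|^2=d_a/\ell\leq Cq^{2i}/\ell$. Write
\[u^*=\sqrt{d_a}\,(R_B^*\otimes1_A)(1_B\otimes\xi'),\qquad\xi':X^{m-b}\to\bar BA.\]
Then $\rho=\xi'\xi'^*$ is a reduced density on $a+b$ legs. By Step 2,
\[\frac12\leq\frac1{\ell\,d(Y)}\sum_k\Tr\big[s_k^*(1_Y\otimes u^*)(z\otimes1)(1_Y\otimes u)s_k\big]=\Phi_\rho(y,z).\]
Since $2b-2j=2r-2i$, Corollary \ref{CorKey}(b) and \eqref{EqZ} give
\[\frac14\leq C\Big(jq^2+\frac{q^{2r}}\ell\Big)\|\Gamma_{2r}\|\,q^{-2r}.\qedhere\]
\end{proof}

\subsection{Finiteness of the principal graph}

\begin{thm}\label{ThmDepth}
There is an absolute constant $r_0\geq20$ such that $P$ has finite depth whenever $j>r_0$.
\end{thm}
\begin{proof}
Suppose that $\Gamma$ is infinite and that $j$ is large. By Lemma \ref{LemNorm} and Proposition \ref{PropGap}, we have $\|\Gamma\|=p+p^{-1}$ with $q_0\leq p\leq q^{2/3}$. By the spectral theorem, $\|\Gamma_s\|=Q_s(\|\Gamma\|)$, so
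\[p^s\leq\|\Gamma_s\|\leq(s+1)p^s\qquad\text{for all }s.\]
Let $n$ be the largest integer with $4n<j$ and let $r=\lfloor n/4\rfloor$. Then
\[\|\Gamma_{2r}\|\,jq^{2-2r}\leq j^2q^{2-2r/3},\]
which tends to $0$ as $j\to\infty$, uniformly in $q\geq q_0$. For $j$ beyond an absolute constant, Proposition \ref{PropLoops} thus yields
\[\Gamma_{2i}(Y,Y)\leq C\|\Gamma_{2r}\|\leq Cjp^{n/2}\]
for all vertices $Y$ and all $r<i\leq n$. The same bound holds for $i\leq r$, since $\Gamma_{2i}(Y,Y)\leq\|\Gamma_{2i}\|$. The matrix $\Gamma_n$ is symmetric with nonnegative integer entries. By \eqref{EqCheb},
\[\sum_Z\Gamma_n(Y,Z)\leq\sum_Z\Gamma_n(Y,Z)^2=\sum_{i=0}^n\Gamma_{2i}(Y,Y)\leq Cj^2p^{n/2}.\]
The norm of such a matrix is at most the supremum of its row sums. Hence $p^n\leq Cj^2p^{n/2}$, and so $q_0^{n/2}\leq Cj^2$. As $n\geq j/4-1$, this bounds $j$ by an absolute constant.
\end{proof}

This proves Theorem \ref{A}. The constant $r_0$ is effective, but we have not tried to make it small.

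\section{The finite depth case}\label{SectArithmetic}

We turn to Theorem \ref{B}. The theorems of Siegel and Loxton used below were brought to bear on subfactors in \cite{CMS}.

\subsection{Facts on fusion categories}

Let $P$ have finite depth and index $\beta=\delta^2\geq4$. The even vertices of $\Gamma$ are the simple objects of a unitary fusion category $\CC$, generated by $V=X\bar X$. Put $F=\Q(\beta)$. On the even vertices, $d$ is the eigenvector of the integer matrix $\Gamma^2$ for the simple eigenvalue $\beta$, normalized by $d(1)=1$. Hence all dimensions in $\CC$ lie in $F$. The same follows for the global dimension $D=\sum_Yd(Y)^2$ of $\CC$ and for the dimensions in the Drinfeld center $\mathcal Z(\CC)$. We need the following published results.
\begin{itemize}
\item[(F1)] The number $\beta$ is a cyclotomic integer \cite[Cor. 8.54]{ENO}.
\item[(F2)] Let $\tau(U)=[U:1]$ be the canonical trace on the complex fusion algebra of $\CC$. Then $\tau=D^{-1}\sum_Ed(Z_E)\operatorname{tr}_E$. Here $E$ runs through the irreducible representations of this algebra, and the $Z_E$ are simple objects of $\mathcal Z(\CC)$ \cite[Thm. 2.13]{Os}.
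\item[(F3)] Let $\nu_n$ be the trace of the rotation on $\Hom(1,V^{\otimes n})$, that is, the $n$-th Frobenius--Schur indicator of $V$. Then
\[\nu_n=\frac1D\sum_Zd(Z)\dim\Hom_\CC(V,Z)\,\theta_Z^n\qquad(n\geq1),\]
where $Z$ runs through the simple objects of $\mathcal Z(\CC)$ \cite[Thm. 4.1]{NS}. The twists $\theta_Z$ are roots of unity \cite{Va,Et}. For $n=0$ the right hand side equals $d(V)=\beta$, by \cite[Prop. 5.4]{ENO}.
\item[(F4)] The mean of the conjugates of a totally positive algebraic integer other than $1$ is at least $3/2$ \cite{Si}.
\item[(F5)] For every $K$ there is $l$ such that each cyclotomic integer whose conjugates all have modulus at most $K$ is a sum of at most $l$ roots of unity \cite{Lo}.
\end{itemize}

\subsection{Integer index}

\begin{thm}\label{ThmInteger}
A finite depth subfactor planar algebra of integer index at least $4$ is not $8$-supertransitive. Consequently, every $r_0$-supertransitive subfactor planar algebra of integer index at least $4$ is Temperley--Lieb.
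\end{thm}
\begin{proof}
Let $\mu$ be the spectral measure of $V$ with respect to $\tau$. It is a probability measure on the eigenvalues of $\Gamma^2$, which are totally nonnegative algebraic integers. Since $F=\Q$, its weights are rational by (F2). Its moments are integers. The image of $\mu$ under any $\sigma\in\Gal(\bar\Q/\Q)$ therefore has the same moments as $\mu$, so it equals $\mu$. In other words, $\mu$ is uniform on every Galois orbit.

Suppose that $P$ is $8$-supertransitive. Then $\mu$ has mean $\tau(V)=1$. Let $\mu_0$ and $\mu_1$ be the weights of $0$ and $1$. By (F4),
\begin{equation}\label{EqSiegel}
1\geq\mu_1+\tfrac32(1-\mu_0-\mu_1),\qquad\text{that is,}\qquad3\mu_0+\mu_1\geq1.
\end{equation}
On the other hand, $V_0,V_2,\dots,V_8$ are simple and inequivalent. So the polynomials $T_i(x)=Q_{2i}(\sqrt x)$, $0\leq i\leq4$, are orthonormal for $\mu$. Integrating $(\sum_iT_i(\lambda)T_i(x))^2$, we see that the weight of a point $\lambda$ is at most $1/\sum_iT_i(\lambda)^2$. The values of the $T_i$ are $1,-1,1,-1,1$ at $0$ and $1,0,-1,1,0$ at $1$. Thus $3\mu_0+\mu_1\leq\frac35+\frac13<1$, contradicting \eqref{EqSiegel}.

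The second assertion follows from the first one and Theorem \ref{A}.
\end{proof}

\begin{rem}
The planar algebra of index $4$ whose principal graph is the affine diagram $E_8^{(1)}$ is $5$-supertransitive. So the number $8$ cannot be replaced by $5$.
\end{rem}

\subsection{Two lemmas on roots of unity}

For irrational indices we must control the degree of $F$. The spectral gap will do this for us.

\begin{lem}\label{LemGauss}
Let $\zeta$ be a root of unity of order $n$ and let $F$ be a number field. The mean of the conjugates of $\zeta$ over $F$ has modulus at most $[F:\Q]\sqrt n/\varphi(n)$, where $\varphi$ is Euler's function. For bounded degree, this tends to $0$ as $n\to\infty$.
\end{lem}
\begin{proof}
The conjugates are the $\zeta^k$ with $k$ in a subgroup $S\subseteq(\Z/n)^\times$ of index at most $[F:\Q]$. Their mean is $\varphi(n)^{-1}\sum_\alpha\sum_{k\in(\Z/n)^\times}\alpha(k)\zeta^k$, where $\alpha$ runs through the characters trivial on $S$. Each inner sum is a Gauss sum, of modulus at most $\sqrt n$.
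\end{proof}

\begin{lem}\label{LemDegree}
Let $K,\epsilon>0$. Consider the cyclotomic integers $\beta$ such that all conjugates of $\beta$ have modulus at most $K$, and all conjugates $\beta'\neq\beta$ satisfy $|\beta'-\beta|\geq\epsilon$. Their degrees over $\Q$ are bounded.
\end{lem}
\begin{proof}
Suppose that $\beta_k$ is a sequence of such numbers whose degrees tend to infinity. By (F5), after passing to a subsequence, $\beta_k$ is the sum of the coordinates of a torsion point $\zeta_k$ in a fixed torus $\mathbb T^l$. By a diagonal argument we may assume that, for each $v\in\Z^l$, the order of the root of unity $\zeta_k^v=\prod_s\zeta_{k,s}^{v_s}$ is either bounded or tends to infinity. The vectors $v$ of the first kind form a subgroup $\Lambda\subseteq\Z^l$. It is finitely generated. So a single cyclotomic field $F_0$ contains $\zeta_k^v$ for all $v\in\Lambda$ and all $k$.

Choose $\sigma\in\Gal(\bar\Q/F_0)$ according to the Haar measure, and consider the random point $\sigma(\zeta_k)/\zeta_k\in\mathbb T^l$. Its Fourier coefficient at $v\in\Lambda$ is $1$. Its Fourier coefficient at $v\notin\Lambda$ tends to $0$, by Lemma \ref{LemGauss}. So its law converges to the Haar measure of the closed subgroup $\Lambda^\perp$. Hence there is $\gamma>0$ such that, for large $k$ and with probability at least $\gamma$, all its coordinates are at distance less than $\epsilon/l$ from $1$. In that event $|\sigma(\beta_k)-\beta_k|<\epsilon$, which forces $\sigma(\beta_k)=\beta_k$. Thus $[F_0(\beta_k):F_0]\leq1/\gamma$, a contradiction.
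\end{proof}

\subsection{Bounded index}

\begin{thm}\label{ThmBounded}
For every $K$ there is $r(K)$ such that every $r(K)$-supertransitive subfactor planar algebra with index in $[4,K]$ is Temperley--Lieb.
\end{thm}
\begin{proof}
Otherwise there are planar algebras $P^{(k)}\neq\TL$ with indices $\beta_k\in[4,K]$ and with $j_k\to\infty$. By Theorem \ref{ThmDepth}, we may assume that they have finite depth. The conjugates of $\beta_k$ are eigenvalues of $\Gamma^2$. By Proposition \ref{PropGap}, those different from $\beta_k=\delta^2$ lie in $[0,\delta'^2]$. We have $\delta^2-\delta'^2\geq c$, because $q\geq q_0$. By (F1) and Lemma \ref{LemDegree}, the fields $F_k=\Q(\beta_k)$ have bounded degree.

For $n<j_k$, the space $\Hom(1,V^{\otimes n})$ has a basis of Temperley--Lieb diagrams, which the rotation permutes. These diagrams correspond to the noncrossing partitions of $n$ points. The only rotation invariant ones are the one-block partition and the partition into singletons. Hence
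\begin{equation}\label{EqNu}
\nu_1=1,\qquad\nu_n=2\quad\text{for }2\leq n<j_k.
\end{equation}
By (F3), we have $\nu_n=\sum_\zeta w_k(\zeta)\zeta^n$ for a finitely supported function $w_k\geq0$ on the roots of unity. Its values lie in $F_k$ and their sum is $\beta_k$. Applying $\sigma\in\Gal(\bar\Q/F_k)$, we get $\nu_n=\sum_\zeta w_k(\zeta)\sigma(\zeta)^n$ for $1\leq n<j_k$. So we may replace $w_k$ by its average over the orbits of $\Gal(\bar\Q/F_k)$, without affecting the formula for these $n$.

Passing to a subsequence, $w_k$ converges pointwise to a function $w\geq0$ with $\sum_\zeta w(\zeta)\leq K$. Fix $n\geq1$. If $\zeta$ has order greater than $s$, then $\zeta^n$ has order greater than $s/n$. By Lemma \ref{LemGauss}, the total contribution of these $\zeta$ to $\sum_\zeta w_k(\zeta)\zeta^n$ tends to $0$ as $s\to\infty$, uniformly in $k$. There are only finitely many other $\zeta$. We may thus pass to the limit in \eqref{EqNu}:
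\[\sum_\zeta w(\zeta)\zeta=1,\qquad\sum_\zeta w(\zeta)\zeta^n=2\quad\text{for all }n\geq2.\]
Now take $n=s!+1$ and let $s\to\infty$. By dominated convergence, the second sum tends to the first one. This is a contradiction.
\end{proof}

\section{Quantum subgroups of free quantum groups}

We come back to Question \ref{Q1}. Compact matrix quantum groups $(G,u)$ are taken in their universal form. They are then determined by their intertwiner spaces \cite{Wo}.

\subsection{Characterization by one moment}

Let $\Fix_G(v)$ be the space of fixed vectors of a representation $v$. Its dimension is the Haar integral of the character of $v$. The space $\Fix_G(u^{\otimes n})$ is spanned by the noncrossing pairings for $G=O_N^+$, and by the noncrossing partitions for $G=S_N^+$. These vectors are linearly independent for $N\geq2$ and $N\geq4$ respectively, see \cite{Ba1,Ba2,BS}. For the free unitary quantum group $U_N^+$, the noncrossing pairings span the fixed vectors of $(u\otimes\bar u)^{\otimes n}$. The \emph{projective version} $PG$ of $G$ is the quantum group generated by $u\otimes\bar u$.

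\begin{thm}\label{ThmQG}
Let $k\geq r_0$.
\begin{itemize}
\item[(a)] If $N\geq2$ and $G\subseteq O_N^+$ satisfies $h(\chi^{2k})=\Cat_k$, then $G=O_N^+$.
\item[(b)] If $N\geq4$ and $G\subseteq S_N^+$ satisfies $h(\chi^k)=\Cat_k$, then $G=S_N^+$.
\item[(c)] If $N\geq2$ and $G\subseteq U_N^+$ satisfies $h((\chi\chi^*)^k)=\Cat_k$, then $PG=PU_N^+$.
\end{itemize}
\end{thm}
\begin{proof}
(c) The endomorphism spaces of the alternating tensor products of $u$ and $\bar u$ form a subfactor planar algebra $P$ with $X=u$ and $\delta=N$. We have $\dim P_k=h((\chi\chi^*)^k)=\dim\TL_k$. So $P$ is $k$-supertransitive, and $P=\TL$ by Theorem \ref{ThmInteger}. Hence $PG$ and $PU_N^+$ have the same intertwiners.

(a) By the proof of (c), $G$ and $O_N^+$ have the same fixed vectors in all even tensor powers of $u$. In particular, all $V_n$ are irreducible representations of $G$. An odd tensor power of $u$ is a sum of $V_n$ with $n$ odd. These have dimension greater than $1$, so there are no nonzero fixed vectors. Thus $G=O_N^+$.

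(b) By assumption, $\Fix_G(u^{\otimes k})$ is spanned by noncrossing partitions. Tensoring with singletons and removing them again, we see that the same holds for $u^{\otimes n}$ with $n\leq k$. In particular, $G$ acts ergodically on $\C^N$. The spaces $P_n=\Fix_G(u^{\otimes n})$ then form a subfactor planar algebra of index $N$, in which $\TL_n$ is the span of the noncrossing partitions \cite{Ba2,Ba3}. It is $k$-supertransitive, so Theorem \ref{ThmInteger} gives $P=\TL$, that is, $G=S_N^+$.
\end{proof}

\begin{rem}
If $G\subseteq O_N^+$ is a finite quantum group and $N\geq2$, the first part of Theorem \ref{ThmInteger} gives the explicit inequality $h(\chi^{16})>\Cat_8=1430$.
\end{rem}

\subsection{Generation and matrix models}

A family of quantum subgroups \emph{topologically generates} $G$ if no proper quantum subgroup of $G$ contains all of them. A unital $*$-representation $\pi$ of $C(G)$ is \emph{inner faithful} if it factors through no proper quantum subgroup \cite{BB}.

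\begin{cor}\label{CorQG}
Let $G=O_N^+$ with $N\geq2$ and $n=2r_0$, or let $G=S_N^+$ with $N\geq4$ and $n=r_0$.
\begin{itemize}
\item[(a)] Quantum subgroups $(G_i)$ topologically generate $G$ if and only if $\bigcap_i\Fix_{G_i}(u^{\otimes n})$ has dimension $\Cat_{r_0}$. In this case, finitely many of them already generate $G$.
\item[(b)] Every proper quantum subgroup of $G$ is contained in a maximal one.
\item[(c)] The Haar state of $G$ is not a weak$^*$ limit of Haar states of proper quantum subgroups.
\item[(d)] A representation $\pi$ of $C(G)$ is inner faithful if and only if the linear equation
\[(\mathrm{id}\otimes\pi)(u^{\otimes n})(x\otimes1)=x\otimes1,\qquad x\in(\C^N)^{\otimes n},\]
has a solution space of dimension $\Cat_{r_0}$.
\end{itemize}
\end{cor}
\begin{proof}
Requiring a given vector to be fixed defines a quantum subgroup. Hence the intersection in (a) is the fixed space of the quantum subgroup generated by the $G_i$. Likewise, the solution space in (d) is the fixed space of the smallest quantum subgroup through which $\pi$ factors. So both criteria follow from Theorem \ref{ThmQG}. An intersection of subspaces of a finite-dimensional space is a finite intersection, which completes (a). By (a), a chain of proper quantum subgroups generates a proper quantum subgroup, and Zorn's lemma gives (b). For (c), the integral of $\chi^n$ over a proper quantum subgroup is at least $\Cat_{r_0}+1$.
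\end{proof}

\section{Outlook: large irrational indices}

Suppose that the answer to Question \ref{Q2} is positive, and take a sequence of planar algebras $P\neq\TL$ whose supertransitivity tends to infinity. By Theorems \ref{A} and \ref{B}, almost all of them have finite depth and irrational index, and the indices tend to infinity. By Proposition \ref{PropGap}, almost every index $\delta^2$ in the sequence is a cyclotomic integer whose other conjugates are at most $(q^{2/3}+q^{-2/3})^2$.

We are not able to exclude such a sequence. The proof of Theorem \ref{ThmBounded} uses the bound on the index twice: to bound the degree of $\Q(\delta^2)$, and to bound the total mass of the functions $w_k$. What is left of Jones's question is thus a problem on fusion categories.

\end{document}
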